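\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{examples}[theorem]{Examples}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Nklt}{Nklt}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\divi}{div}
\DeclareMathOperator{\mult}{mult}
\newcommand{\OO}{\mathcal O}
\newcommand{\J}{\mathcal J}
\newcommand{\Q}{\mathbb Q}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fm}{\mathfrak m}

\title{Pluriadjoint embeddings with almost linear bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

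This paper deals with very ampleness of the divisors $kK_X+mL$, where $L$ is an ample divisor on a smooth complex projective $n$-fold $X$ and $k$ does not depend on $n$.

Fujita's conjecture [Fu] says that $K_X+mL$ is very ample for $m\ge n+2$. For every fixed $k$ it therefore predicts a bound on $m$ which is linear in $n$, whereas the published bounds are exponential. We show that a bounded number of canonical divisors brings the growth down to $n^{1+\epsilon}$.

\begin{theorem}\label{A}
Let $L$ be an ample divisor on a smooth complex projective variety $X$ of dimension $n$, and let $k\ge2$ be an integer. Then $kK_X+mL$ is very ample for all integers
$$m\ge 400\,k\,n\,(4n)^{1/(k-1)}.$$
In particular, $3K_X+mL$ is very ample for $m\ge 2400\,n^{3/2}$. If $0<\epsilon\le1$ and $k=1+\lceil1/\epsilon\rceil$, then in every dimension $kK_X+mL$ is very ample for $m\ge1600\,k\,n^{1+\epsilon}$.
\end{theorem}

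On $\mathbb P^n$ one needs $m>k(n+1)$, so the limiting exponent $1$ is optimal.

The first result of this kind is due to Demailly [De1], who proved that $2K_X+12n^nL$ is very ample (see [ELN] for an algebraic approach). Work of Siu [Si1] and Demailly [De2] lowered the bound to $m\ge2+\binom{3n+1}{n}$. The published polynomial bounds that we know of let $k$ grow linearly with $n$. They use the fact that $K_X+(n+1)D+L$ is very ample if $D$ is ample and free (see [La, 1.8.23] and [Mu, Theorem E]). The freeness theorems of Han [Ha] and OpenAI [OA] allow one to take $D=K_X+m'L$ with $m'$ linear in $n$, which gives $k=n+2$ and $m$ of order $n^2$.

Theorem \ref{A} is a special case of a numerical criterion, in which the coefficient of $K_X$ can be any rational number greater than $1$.

\begin{theorem}\label{B}
Let $X$ be as above, let $\kappa>0$ be rational, and let $M$ be an ample $\Q$-divisor such that $H=(1+\kappa)K_X+M$ is integral. Assume that for some real number
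$$m\ge400\,(1+\kappa)\,n\,(4n)^{1/\kappa}$$
we have $M^d\cdot W\ge m^d$ for all subvarieties $W\subseteq X$ of every dimension $d\ge1$. Then:
\begin{enumerate}
\item $H$ is very ample.
\item If $x_1,\dots,x_r$ are distinct points and $s_1,\dots,s_r\ge0$ are integers with
$$31(1+\kappa)(4\log n+5)\sum_{i=1}^r\Big(1+\frac{s_i}{n}\Big)^n<m,$$
then $H^0(H)\to\bigoplus_i\OO_X(H)\otimes\OO_X/\fm_{x_i}^{s_i+1}$ is surjective.
\end{enumerate}
\end{theorem}

The proof compares two numbers of linear conditions. A point of multiplicity $n+1$ costs volume at most $(n+1)^n$. We show that for a suitable adjoint divisor, a singularity which is not klt along a subvariety $W$ of positive dimension always costs more (Proposition \ref{main}). A general divisor with the prescribed multiplicity then has only isolated non-klt points, and Nadel vanishing applies.

The lower bound is proved by descending induction on $\dim W$. If it fails at $W$, the bounds for larger subvarieties, together with a relative canonical model, give global sections which vanish to high order and form a system of parameters at $W$. An elementary inequality for Artinian rings (Section 2) shows that their products already account for too many conditions.

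Several ingredients come from elsewhere. Using an extra copy of $K_X$ to turn singular divisors into sections is the idea of [De1] and [Si1]. Comparing a global loss of volume with a local colength is familiar from K-stability, see [Li]. Measuring how fast base loci grow with the order of vanishing is the point of view of Ambro and Ito [AI].

We do not prove Fujita's conjecture, nor a linear bound for any fixed $k$. Our estimate blows up as $\kappa\to0$, so it gives no uniform bound for $k=1$. A result with a weaker bound in that case was announced by Siu [Si2].

\section{Preliminaries}

Throughout, $X$ is a smooth complex projective variety of dimension $n\ge1$. If $E$ is a prime divisor on a smooth projective birational model $\pi\colon Y\to X$, its centre is $\pi(E)$ and its log discrepancy is $A(E)=1+\ord_EK_{Y/X}$. For an effective $\Q$-divisor $\Delta$ we write $\Nklt(\Delta)$ for the zero set of the multiplier ideal $\J(\Delta)$. The length of a module is denoted by $\ell$.

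Besides standard facts on multiplier ideals from [La], we use the following two results.

\begin{theorem}[{[FEM, Theorem 1.1]}]\label{fem}
Let $W\subset X$ be a subvariety of codimension $c\ge1$ and let $\fa$ be a proper ideal of finite colength in $R=\OO_{X,W}$. Then
$$\ell(R/\fa)\ge\frac{c^c}{c!\,\lct(\fa)^c},$$
where the log canonical threshold is taken at the generic point of $W$.
\end{theorem}

\begin{theorem}\label{mmp}
Let $(Y,\Theta)$ be a projective klt pair of dimension $n$, with $\Theta$ a $\Q$-divisor.
\begin{enumerate}
\item {\rm([BCHM, Theorem 1.2])} If $\pi\colon Y\to X$ is a birational morphism, then $(Y,\Theta)$ has a canonical model $g\colon(X',\Theta')\to X$. The pair $(X',\Theta')$ is klt, $K_{X'}+\Theta'$ is $g$-ample, and $g_*\OO(l(K_{X'}+\Theta'))=\pi_*\OO(l(K_Y+\Theta))$ for sufficiently divisible $l$.
\item {\rm([KM, Theorem 3.7])} The cone $\overline{NE}(Y)$ is generated by its $(K_Y+\Theta)$-nonnegative part and by curves $C$ with $0>(K_Y+\Theta)\cdot C\ge-2n$.
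\end{enumerate}
\end{theorem}

\begin{corollary}\label{sections}
Let $\Delta$ be an effective $\Q$-divisor on $X$ and $E$ a prime divisor over $X$ with $\ord_E\Delta\ge A(E)$. Let $P$ be an ample $\Q$-divisor with $P\cdot C\ge2n+1$ for all curves $C$. Then for sufficiently divisible $l$ the sections $s$ of $l(K_X+\Delta+P)$ satisfying
$$\ord_Es\ge l\,(\ord_E\Delta-A(E))$$
have no common zero outside $\Nklt(\Delta)$.
\end{corollary}

\begin{proof}
Take a log resolution $\pi\colon Y\to X$ of $\Delta$ on which $E$ appears, and write
$$\pi^*(K_X+\Delta)=K_Y+\Theta+G-F.$$
Here $\Theta,G,F$ are effective without common components, the coefficients of $\Theta$ are $<1$, and those of $G$ are $\ge1$. Then $F$ is exceptional, $G$ maps onto $\Nklt(\Delta)$, and $E$ has coefficient $\ord_E\Delta-A(E)+1$ in $G$.

Let $g\colon(X',\Theta')\to X$ be the canonical model of the klt pair $(Y,\Theta)$. Over the complement of $\Nklt(\Delta)$ we have $K_Y+\Theta=\pi^*(K_X+\Delta)+F$, so there $g$ is an isomorphism and $\Theta'=\Delta$.

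A curve on which $K_{X'}+\Theta'$ is negative is not contracted by $g$, so $g^*P$ has degree at least $2n+1$ on it. By Theorem \ref{mmp}(2), the divisor $K_{X'}+\Theta'+a\,g^*P$ is nef for $a=2n/(2n+1)$. It is ample for $a\gg0$, and hence also for $a=1$. Thus $l(K_{X'}+\Theta'+g^*P)$ is free for sufficiently divisible $l$. Its sections are those of $l(\pi^*(K_X+\Delta+P)+F-G)$, that is, the sections $s$ of $l(K_X+\Delta+P)$ with $\pi^*\divi s\ge lG$. This proves the corollary.
\end{proof}

\begin{definition}
For an ample $\Q$-divisor $D$, a prime divisor $E$ over $X$ and a rational number $a>0$, put
$$v(D,E,a)=\vol(D)-\vol(\pi^*D-aE)=\lim_l\frac{n!}{l^n}\dim\frac{H^0(lD)}{\{s:\ord_Es\ge la\}},$$
where $l$ runs over sufficiently divisible integers. We write $v(D,E)=v(D,E,A(E))$.
\end{definition}

\begin{lemma}\label{mono}
\begin{enumerate}
\item If $D'-D$ is ample or zero, then $v(D,E,a)\le v(D',E,a)$.
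\item If $t\ge1$ is rational, then $v(D,E,ta)\le t^nv(D,E,a)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Multiplication by a section of $l(D'-D)$ which does not vanish on the centre of $E$ is injective on the quotients in the definition. This gives (1). For (2), homogeneity and (1) give $v(D,E,ta)=t^nv(D/t,E,a)\le t^nv(D,E,a)$.
\end{proof}

By a graded series of $D$ we mean subspaces $U_l\subseteq H^0(lD)$, indexed by the multiples of a fixed integer, with $U_lU_{l'}\subseteq U_{l+l'}$. Its \emph{covolume} is $\limsup_l n!\,l^{-n}\dim (H^0(lD)/U_l)$. The next proof uses subadditivity in the manner of [ELS].

\begin{lemma}\label{generic}
Let $1\le d\le n$ and let $U_\bullet$ be a graded series of an ample $\Q$-divisor $D$, of covolume $\delta$. Assume that $\delta<\Gamma\le D^n$, and that $v(D,E)\ge\Gamma$ for every $E$ whose centre has dimension $\ge d$. Then for some $l$ there is a nonzero $s\in U_l$ with $\dim\Nklt(\frac1l\divi s)<d$.
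\end{lemma}

\begin{proof}
Since $\delta<D^n$, we have $U_l\ne0$ for large $l$. Let $\fb_l$ be the base ideal of $U_l$. Fix an index $p>1$ with $(1-1/p)^{-n}\delta<\Gamma$. Let $\J_p$ be the asymptotic multiplier ideal of level $p$, and fix $l\ge2$ such that $\J_p=\J(\fb_l^{p/l})$. By [La, 11.1.19 and 11.2.3] we have $\fb_{pq}\subseteq\J_{pq}\subseteq\J_p^{\,q}$ for all $q$.

For general $s\in U_l$ we have $\J(\frac1l\divi s)=\J(\fb_l^{1/l})$ by [La, 9.2.26]. Suppose that the zero set of this ideal has dimension $\ge d$. Then some $E$ with centre of dimension $\ge d$ satisfies $\ord_E\fb_l\ge lA(E)$. Hence
$$\ord_E\J_p>\tfrac pl\ord_E\fb_l-A(E)\ge(p-1)A(E),$$
so every element of $U_{pq}$ has order at least $q(p-1)A(E)$ along $E$. This gives $v(D,E,(1-1/p)A(E))\le\delta$. By Lemma \ref{mono}(2) we get $v(D,E)<\Gamma$, a contradiction.
\end{proof}

\section{The length lemma}

Suppose that the powers of $f_1,\dots,f_c$ die out quickly in an Artinian ring. The following lemma says that a definite part of the ring then survives modulo a power of $(f_1,\dots,f_c)$. The integers $q_j$ let us discount those $f_j$ whose powers die out slowly.

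\begin{lemma}\label{length}
Let $S$ be an Artinian local ring, let $f_1,\dots,f_c$ lie in its maximal ideal, and put $I=(f_1,\dots,f_c)$. Then for all positive integers $T,q_1,\dots,q_c$,
$$q_1\cdots q_c\;\ell(S/I^T)\ \ge\ \ell(S)-\frac1T\sum_{j=1}^c\frac1{q_j}\sum_{i\ge1}\ell(f_j^iS).$$
\end{lemma}

\begin{proof}
Order the exponents $\alpha\in\mathbb Z_{\ge0}^c$ first by $|\alpha|=\sum\alpha_j$ and then lexicographically. Let $S_{\ge\alpha}$ and $S_{>\alpha}$ be the ideals generated by the monomials $f^\beta$ with $\beta\ge\alpha$ and $\beta>\alpha$, respectively. Put $b(\alpha)=\ell(S_{\ge\alpha}/S_{>\alpha})$. Then
$$\sum_\alpha b(\alpha)=\ell(S),\qquad\sum_{|\alpha|<T}b(\alpha)=\ell(S/I^T).$$

The module $S_{\ge\alpha}/S_{>\alpha}$ is generated by $f^\alpha$, and multiplication by $f^\beta$ maps it onto $S_{\ge\alpha+\beta}/S_{>\alpha+\beta}$. Hence $b(\alpha+\beta)\le b(\alpha)$.

If $\alpha_j\ge i$, then $f^\alpha\in f_j^iS$, so $S_{\ge\alpha}/S_{>\alpha}$ is also a graded piece of the induced filtration of $f_j^iS$. Thus $\sum_{\alpha_j\ge i}b(\alpha)\le\ell(f_j^iS)$. Summing over $i$, we get
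$$\sum_\alpha\alpha_j\,b(\alpha)\le\sum_{i\ge1}\ell(f_j^iS).$$

Let $\Sigma$ be the set of $\alpha$ with $\sum_j\alpha_j/q_j<T$. Then
$$\sum_{\alpha\notin\Sigma}b(\alpha)\le\frac1T\sum_j\frac1{q_j}\sum_\alpha\alpha_j\,b(\alpha),$$
so $\sum_{\alpha\in\Sigma}b(\alpha)$ is at least the right-hand side of the required inequality. Finally, put $\alpha^*=(\lfloor\alpha_j/q_j\rfloor)_j$. For $\alpha\in\Sigma$ we have $|\alpha^*|<T$ and $b(\alpha)\le b(\alpha^*)$. The fibres of $\alpha\mapsto\alpha^*$ have $q_1\cdots q_c$ elements, so $\sum_{\alpha\in\Sigma}b(\alpha)\le q_1\cdots q_c\,\ell(S/I^T)$.
\end{proof}

\section{Proof of Theorem \ref{B}}

Put
$$P=\frac{M}{31(1+\kappa)},\qquad B=\frac{m}{31(1+\kappa)},\qquad N=K_X+31P.$$
Then $H=(1+\kappa)N$, $B>12\,n\,(4n)^{1/\kappa}$, and $P^d\cdot W\ge B^d$ for all $W$ of dimension $d\ge1$. In particular $P\cdot C\ge2n+1$ for all curves $C$, and $N$ is ample by Theorem \ref{mmp}(2).

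For $1\le d\le n$ define rational numbers
$$h_d=1+\sum_{d<j\le n}\frac1j,\qquad\gamma=\frac{h_1+\frac14}{\kappa},\qquad\kappa_d=\frac{h_d+\frac14}{\gamma}.$$
Thus $h_d\le1+\log(n/d)$ and $\kappa=\kappa_1>\dots>\kappa_n>0$. Finally, put
$$N_d=\kappa_dN+30P,\qquad\Gamma_d=\frac{n^n}{4h_1+1}\cdot\frac{B^d}{d!}.$$

Since $e^{5/4}<4$, we have $e^\gamma\le(4n)^{1/\kappa}$ and $e^{\gamma\kappa_i}\le4n/i$. Hence $\Gamma_i/\Gamma_{i-1}=B/i\ge e^{\gamma(1+\kappa_i)}$ for $2\le i\le n$. As the $\kappa_i$ decrease, it follows that
\begin{equation}\label{ratio}
\Gamma_{d+j}\ge e^{j\gamma(1+\kappa_{d+j})}\,\Gamma_d\qquad(1\le d<d+j\le n).
\end{equation}
Moreover $n^n/n!\le e^n$, so for every $d$
\begin{equation}\label{top}
\Gamma_1\le\dots\le\Gamma_n\le(eB)^n\le(30P)^n\le N_d^n.
\end{equation}

\begin{proposition}\label{main}
If $E$ is a prime divisor over $X$ whose centre has dimension $d\ge1$, then $v(N_d,E)\ge\Gamma_d$.
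\end{proposition}

\begin{proof}
Suppose not, and take a counterexample $E$ with $d$ as large as possible. Let $W$ be its centre, $c=n-d\ge1$ and $A=A(E)$.

\smallskip
\emph{Step 1. A system of parameters at $W$.}
Fix $1\le j\le c$ and put $t=1+j\gamma(1+\kappa_{d+j})/n$. By \eqref{ratio} we have $t^n\le\Gamma_{d+j}/\Gamma_d$. Consider the graded series
$$U_l=\{s\in H^0(lN_{d+j}):\ord_Es\ge ltA\}.$$
By Lemma \ref{mono} its covolume is
$$v(N_{d+j},E,tA)\le t^nv(N_d,E)<\Gamma_{d+j}.$$
If $E'$ has centre of dimension $d'\ge d+j$, the maximality of $d$ gives
$$v(N_{d+j},E')\ge v(N_{d'},E')\ge\Gamma_{d'}\ge\Gamma_{d+j}.$$
By \eqref{top} and Lemma \ref{generic} there is an effective $\Delta\sim_\Q N_{d+j}$ with $\ord_E\Delta\ge tA$ and $\dim\Nklt(\Delta)<d+j$.

Now $K_X+\Delta+P\sim_\Q(1+\kappa_{d+j})N$ and $(t-1)/(1+\kappa_{d+j})=j\gamma/n$. Corollary \ref{sections} therefore shows that, for sufficiently divisible $l_0$, the base locus of
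$$V_j=\{s\in H^0(l_0N):\ord_Es\ge w_j\},\qquad w_j=\frac{l_0\,j\gamma A}{n},$$
has dimension less than $d+j$. Fix one $l_0$ which works for all $j$ and for which $l_0N$ is very ample.

Choose successively $F_c\in V_c,\dots,F_1\in V_1$ so that $F_j$ does not vanish identically on any component of $\{F_c=\dots=F_{j+1}=0\}$. This is possible because, inductively, those components have dimension $d+j$. All the $F_j$ vanish on $W$, so $W$ is a component of their common zero set.

Let $F_0\in H^0(l_0N)$ be a section which does not vanish identically on $W$. Then the functions $f_j=F_j/F_0$ generate a proper ideal $I$ of finite colength in $R=\OO_{X,W}$, and $\ord_Ef_j\ge w_j$.

\smallskip
\emph{Step 2. A lower bound for a colength.}
For real $\mu$ let $\fa_\mu=\{g\in R:\ord_Eg\ge\mu\}$ and $\varphi(\mu)=\ell(R/\fa_\mu)$. The function $\varphi$ is nondecreasing and vanishes for $\mu\le0$. Put
$$\nu=\limsup_{\mu\to\infty}\frac{c!\,\varphi(\mu)}{\mu^c}.$$
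This is finite, because $\fa_\mu\supseteq\fm_R^{\lceil\mu\rceil}$. Since $\lct(\fa_\mu)\le A/\mu$, Theorem \ref{fem} gives $\nu\ge(c/A)^c$.

For sufficiently divisible $l$ put
$$\lambda=\frac{lAc}{n},\qquad T=\frac{l\kappa_d}{l_0}\in\mathbb Z.$$
As $\varphi$ is monotone, we can let $l\to\infty$ along a sequence for which $\varphi(\lambda)=(\nu+o(1))\lambda^c/c!$.

We apply Lemma \ref{length} to $S=R/\fa_\lambda$ with $q_j=\lceil d/j\rceil$. These integers satisfy
$$\prod_{j=1}^cq_j\le\prod_{j=1}^d\frac{d+j}{j}\le4^d,\qquad
\sum_{j=1}^c\frac1{jq_j}\le\sum_{j=1}^n\frac1{\max(j,d)}=h_d.$$
The module $f_j^iS$ is a quotient of $R/\fa_{\lambda-iw_j}$, so
$$\sum_{i\ge1}\ell(f_j^iS)\le\sum_{i\ge1}\varphi(\lambda-iw_j)\le\frac1{w_j}\int_0^\lambda\varphi(\mu)\,d\mu\le(\nu+o(1))\frac{\lambda^c}{c!}\cdot\frac{\lambda}{(c+1)w_j}.$$
By the choice of $\lambda$, $T$ and $w_j$,
$$\frac1T\sum_{j=1}^c\frac{\lambda}{(c+1)q_jw_j}=\frac{c}{c+1}\cdot\frac1{\gamma\kappa_d}\sum_{j=1}^c\frac1{jq_j}\le\frac{h_d}{h_d+\frac14}\le1-\frac1{4h_1+1}.$$
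We also have $\nu\lambda^c\ge l^cc^c(c/n)^c\ge l^cc^ce^{-d}$. Hence Lemma \ref{length} gives
\begin{equation}\label{colength}
\Lambda:=\ell\big(R/(\fa_\lambda+I^T)\big)\ge\frac{1-o(1)}{(4h_1+1)(4e)^d}\cdot\frac{c^c}{c!}\,l^c.
\end{equation}

\smallskip
\emph{Step 3. Independent global sections.}
Choose $g_1=1,g_2,\dots,g_a\in R$ such that the ideals $I+(g_i,\dots,g_a)$ give a composition series of $R/I$. Since $P$ is ample, we can write $g_i=G_i/G_0$, where $G_0,\dots,G_a$ are sections of an integral multiple $pP$ and $G_0$ does not vanish identically on $W$. The integer $p$ is independent of $l$.

List the elements $g_if^\alpha$ with $|\alpha|<T$, ordering them first by $\alpha$ as in Section 2 and then by $i$. The product of $\fm_R$ with any member of this list lies in the ideal generated by $I^T$ and the later members. Discard each member which lies in the ideal generated by $\fa_\lambda+I^T$ and the later members. We are left with elements $\sigma_1,\dots,\sigma_\Lambda$ and a chain
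$$R=J_0\supset J_1\supset\dots\supset J_\Lambda=\fa_\lambda+I^T$$
in which $J_{b-1}/J_b\simeq R/\fm_R$ is generated by $\sigma_b$. Each $\sigma_b=g_if^\alpha$ is the local expression of the global section $G_iF^\alpha F_0^{T-|\alpha|}$ of $pP+l\kappa_dN$.

By Serre vanishing and asymptotic Riemann--Roch, there are sections $u_1,\dots,u_\rho$ of $(30l-p)P$ whose restrictions to $W$ are linearly independent, where
\begin{equation}\label{along}
\rho\ge(1-o(1))\frac{(30B)^d}{d!}\,l^d.
\end{equation}

The $\Lambda\rho$ products $\sigma_bu_i$ are sections of $lN_d$, and they are linearly independent modulo $J_\Lambda$. Indeed, write a nontrivial linear combination as $\sum_b\sigma_by_b$ with $y_b$ in the span of the $u_i$, and take the least $b$ with $y_b\ne0$. Then $y_b$ is a unit at the generic point of $W$, so the combination is nonzero in $J_{b-1}/J_b$.

Since $\fa_{lA}\subseteq\fa_\lambda\subseteq J_\Lambda$, these products are independent modulo the sections of order $\ge lA$ along $E$. From \eqref{colength} and \eqref{along} we obtain
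$$v(N_d,E)\ge\frac{n!\,c^c}{c!}\cdot\frac{(30B)^d}{(4h_1+1)(4e)^d\,d!}.$$
Consecutive terms of the sequence $i^i/i!$ have ratio $(1+1/i)^i\le e$, so $n!\,c^c/c!\ge e^{-d}n^n$. As $4e^2<30$, we conclude that
$$v(N_d,E)\ge\Big(\frac{30}{4e^2}\Big)^d\Gamma_d\ge\Gamma_d.$$
This contradicts the choice of $E$.
\end{proof}

We now prove part (2) of the theorem. Consider the graded series
$$U_l=H^0\Big(\OO_X(lN_1)\otimes\prod_i\fm_{x_i}^{l(n+s_i)}\Big).$$
Its covolume is at most $\sum(n+s_i)^n$. By the hypothesis of (2) and the inequality $4h_1+1\le4\log n+5$, this is less than $\Gamma_1$. If the centre of $E$ has dimension $d\ge1$, then Lemma \ref{mono} and Proposition \ref{main} give $v(N_1,E)\ge v(N_d,E)\ge\Gamma_1$.

By \eqref{top} and Lemma \ref{generic} there is an effective $\Delta\sim_\Q N_1$ such that $\Nklt(\Delta)$ is finite and $\mult_{x_i}\Delta\ge n+s_i$ for all $i$. The latter implies $\J(\Delta)\subseteq\fm_{x_i}^{s_i+1}$ by [La, 9.3.2]. The divisor
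$$H-K_X-\Delta\sim_\Q(1+\kappa)N-K_X-\kappa N-30P=P$$
is ample, so $H^1(\OO_X(H)\otimes\J(\Delta))=0$ by Nadel's theorem [La, 9.4.8]. Thus $H^0(H)$ surjects onto the sections of $H$ over the finite scheme defined by $\J(\Delta)$, and hence onto the required jets.

For part (1) we apply (2) to two points with $s_1=s_2=0$, and to one point with $s_1=1$. We need
$$(4\log n+5)\max\{2,(1+1/n)^n\}<B.$$
The left-hand side equals $10$ for $n=1$ and is at most $e(4\log n+5)<12n$ for $n\ge2$. Since $B>12n$, the theorem is proved.\qed

\section{Adjoint and pluriadjoint systems}

\begin{proof}[Proof of Theorem \ref{A}]
Apply Theorem \ref{B} with $\kappa=k-1$ and $M=mL$. The condition on degrees holds because $L^d\cdot W$ is a positive integer. For $k=3$ the bound equals $2400\,n^{3/2}$. If $k-1\ge1/\epsilon\ge1$, then $(4n)^{1/(k-1)}\le4n^\epsilon$.
\end{proof}

Adding a nef divisor to $M$ does not decrease its degrees, so Theorem \ref{A} remains true after any nef twist. Fractional values of $\kappa$ give information on $K_X+mL$ itself.

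\begin{corollary}\label{tau}
Let $L$ be ample and assume that $\tau L-K_X$ is nef for some rational $\tau\ge0$. Then for every rational $\kappa>0$ the divisor $K_X+mL$ is very ample for all integers
$$m\ge\kappa\tau+400\,(1+\kappa)\,n\,(4n)^{1/\kappa}.$$
\end{corollary}

\begin{proof}
We have $K_X+mL=(1+\kappa)K_X+M$, where $M=(m-\kappa\tau)L+\kappa(\tau L-K_X)$. This divisor is ample and $M^d\cdot W\ge(m-\kappa\tau)^d$, so Theorem \ref{B} applies.
\end{proof}

\begin{examples}
(1) Let $m_k(n)$ be the least integer such that $kK_X+mL$ is very ample for all $m\ge m_k(n)$ and all polarized $n$-folds $(X,L)$. Projective space and Theorem \ref{A} give
$$k(n+1)+1\le m_k(n)\le\big\lceil1600\,k\,n^{k/(k-1)}\big\rceil\qquad(k\ge2).$$
Consequently
$$\lim_{k\to\infty}\ \limsup_{n\to\infty}\frac{\log m_k(n)}{\log n}=1.$$

(2) The constant in Theorem \ref{A} is absolute, so $k$ may also vary with $n$. If $k\ge3+\log_2n$, then $(4n)^{1/(k-1)}\le2$ and $k(K_X+800nL)$ is very ample.
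\end{examples}

In our proof the factor $n^{1/(k-1)}$ comes from the harmonic sum $h_1$. Removing it for even one value of $k$ would establish the following consequence of Fujita's conjecture, which we leave open.

\begin{conjecture}
There are integers $k$ and $C$ such that $m_k(n)\le Cn$ for all $n$.
\end{conjecture}

\end{document}
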